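\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\def\cH{{\mathcal H}}\def\cE{{\mathcal E}}\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}\def\cU{{\mathcal U}}
\def\bA{{\mathbf A}}\def\bB{{\mathbf B}}\def\bS{{\mathbf S}}\def\bT{{\mathbf T}}
\def\a{\alpha}\def\e{\varepsilon}\def\f{\phi}\def\k{\kappa}\def\g{\gamma}
\def\E{\mathbb{E}}\def\Pr{\mathbb{P}}\def\Q{\mathbb{Q}}\def\one{\mathbf{1}}
\newcommand{\brac}[1]{\left(#1\right)}
\newcommand{\set}[1]{\left\{#1\right\}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Proposition}{Proposition}

\begin{document}
\title{The sharp constant in the spread theorem\\ for symmetric hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
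We show that if $\cH$ is a $\k$-spread, $r$-uniform hypergraph with enough symmetry, then a random set of density $(1+o(1))\log r/\k$ contains an edge of $\cH$ with high probability. The constant $1$ is that of the coupon collector and is best possible. Only the spread of small sets enters the leading term, and the bound is unchanged if the edge must be rainbow in a random coloring with exactly $r$ colors. This gives a general criterion for sharp thresholds, which includes Kahn's asymptotic solution of Shamir's problem. For spread hypergraphs with no symmetry, we show that the same density completes a small seed chosen in advance.
\end{abstract}

\section{Introduction}
The order of magnitude of a threshold can now often be read off from a short counting argument. This is due to the spread theorem of Frankston, Kahn, Narayanan and Park \cite{FKNP}, which grew out of work on sunflowers \cite{ALWZ} and was followed by Park and Pham's proof of the Kahn--Kalai conjecture \cite{PP}. These theorems carry a logarithmic factor. For some structures it can be removed \cite{KNP,EP,Spiro}, the best known being the square of a Hamilton cycle. Bell and Frieze \cite{BF} carried this over to rainbow copies in edge transitive hypergraphs, at the price of a few spare colors. They closed by asking for a failure probability tending to zero and for a palette of minimum size. Han and Yuan \cite{HY} then removed the spare colors.

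For many basic structures the logarithm is really there, and one would like to know the constant in front of it. The general theorems do not supply it, and it has been found one problem at a time. For perfect matchings in random hypergraphs (Shamir's problem) the order of magnitude was found by Johansson, Kahn and Vu \cite{JKV} and follows at once from \cite{FKNP}, but the constant needed a long separate argument of Kahn \cite{K1}. We show here that in the presence of symmetry, spread alone gives the right constant, with or without colors.

\paragraph{Some notation}
Logarithms are natural. For a finite set $X$, the set $X_p$ contains each element independently with probability $\min\set{p,1}$. Let $\cH$ be a hypergraph with vertex set $X$ and no isolated vertices, and let $\bA$ be a uniformly random edge. We call $\cH$ {\em $r$-bounded} or {\em $r$-uniform} if its edges have at most or exactly $r$ vertices, and {\em $\k$-spread} if $\Pr(S\subseteq\bA)\le\k^{-|S|}$ for all $S\subseteq X$. In a {\em random $q$-coloring} the vertices get independent uniform colors from $[q]$, and an edge is {\em rainbow} if its colors are distinct.

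\begin{theorem}[\cite{FKNP}]\label{old}
There is an absolute constant $C$ such that if $\cH$ is $r$-bounded and $\k$-spread and $p\ge C\log r/\k$, then $X_p$ contains an edge of $\cH$ w.h.p.\ as $r\to\infty$.
\end{theorem}

The colored version was proved by Bell, Frieze and Marbach \cite{BFM} for $\k=\Omega(r)$, and by Han and Yuan in general.

\begin{theorem}[\cite{HY}]\label{oldrainbow}
With a larger $C$, the edge in Theorem \ref{old} can be taken to be rainbow in a random $q$-coloring, for any $q\ge r$.
\end{theorem}

The best published constant that we know in Theorem \ref{old} is $3.998/\log2\approx5.77$, due to Tran and Vu \cite{TV}. Bell \cite{Bell} showed that the failure probability decays exponentially in $\k p$. The limit on both results is set by the {\em coupon collector}, whose edges are the transversals of $r$ disjoint blocks of size $\k$. There $X_p$ contains an edge with probability $(1-(1-p)^\k)^r$, so we cannot take $C<1$.

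We need two definitions. The first weakens spread by asking less of large sets. For $0<\g\le1\le K$, an $r$-bounded hypergraph is {\em $(\k,\g,K)$-spread} if
\begin{equation}\label{spread}
\Pr(S\subseteq\bA)\le
\begin{cases}\k^{-|S|}&\text{if }|S|\le\lceil\g r\rceil,\\
(K/\k)^{|S|}&\text{otherwise.}\end{cases}
\end{equation}
Ordinary spread is the case $\g=K=1$. The distinction matters for constants. For perfect matchings of the complete $k$-uniform hypergraph, ordinary spread loses a factor $e^{k-1}$ that \eqref{spread} does not.

The second definition strengthens the edge transitivity assumed in \cite{BF}. We call $\cH$ {\em $\delta$-homogeneous} if it has a group $\Gamma$ of automorphisms that is transitive on edges and satisfies
\begin{equation}\label{homog}
|\Gamma_Ax|\ge\delta\,|A\cap\Gamma x|\qquad\text{for all }A\in\cH\text{ and }x\in A.
\end{equation}
Here $\Gamma_A$ is the setwise stabilizer of $A$. The coupon collector is $1$-homogeneous, and so is any linear code, with its codewords viewed as transversals. The copies of a graph $G$ in $K_n$ are $\delta$-homogeneous if each edge orbit of $G$ has at least $\delta e(G)$ edges, and likewise for hypergraphs. This covers perfect matchings, $F$-factors, Hamilton cycles and their fixed powers.

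Our main result says that among these hypergraphs the coupon collector is asymptotically the worst.

\begin{theorem}\label{main}
For all $\e,\delta,\g\in(0,1]$ and $K\ge1$ there is $C=C(\e,\delta,\g,K)$ such that the following hold for every $r$-uniform, $\delta$-homogeneous, $(\k,\g,K)$-spread hypergraph $\cH$ and every $p\in[0,1]$.
\begin{enumerate}[(a)]
\item $\Pr(X_p\text{ contains no edge of }\cH)\le Cre^{-(1-\e)\k p}$.
\item For every $q\ge r$, in a random $q$-coloring,
\[\Pr(X_p\text{ contains no rainbow edge of }\cH)\le Cre^{-(1-\e)\k p}.\]
\item For every increasing family $\cU\subseteq2^X$, with $\bA$ independent of $X_p$,
\[\Pr(X_{p+C/\k}\in\cU)\ge\Pr(\bA\cup X_p\in\cU)-Cre^{-(1-\e)\k p}.\]
\end{enumerate}
\end{theorem}

So for homogeneous hypergraphs, Theorems \ref{old} and \ref{oldrainbow} hold with any constant $C>1$. Part (c) says that above this density, a whole planted edge is worth only $O(1/\k)$ of extra density, for every increasing property.

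Symmetry is used only in the last step of the proof. Without it we obtain the same bound, provided that we are given a small seed.

\begin{theorem}\label{seed}
For all $\e,\delta,\g\in(0,1]$ and $K\ge1$ there is $C$ such that the following holds for every $r$-bounded, $(\k,\g,K)$-spread hypergraph $\cH$ and every $p\in[0,1]$. There is a random set $\bT\subseteq\bA$ with $\E|\bT|\le\delta r$ such that, for $X_p$ independent of $\bT$,
\[\Pr(\bT\cup X_p\text{ contains no edge of }\cH)\le Cre^{-(1-\e)\k p}.\]
\end{theorem}

The seed is chosen before $X_p$, unlike the fragments in \cite{FKNP,PP}, and the coupon collector shows that the constant is again best possible. We have not been able to remove the seed in general; see Section \ref{final}.

Theorem \ref{main} locates some thresholds exactly. Call a sequence of $r$-uniform hypergraphs, with $r\to\infty$, {\em locally uniform} if for every $\e>0$ there are $\g,K$ such that all but finitely many are $((1-\e)|X|/r,\g,K)$-spread.

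\begin{corollary}\label{sharp}
Fix $\e,\delta>0$. Take a locally uniform sequence of $\delta$-homogeneous hypergraphs, randomly colored with exactly $r$ colors. Then w.h.p.\ $X_p$ contains a rainbow edge if $p|X|\ge(1+\e)r\log r$, and contains none if $p|X|\le(1-\e)r\log r$.
\end{corollary}

In Section \ref{appl} we check the hypothesis for Hamilton cycles and for hypergraph perfect matchings. In particular this gives a short proof of the main theorem of \cite{K1}.

The proof does not use fragmentation. It works in the planted model, which Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ} used to prove Theorem \ref{old}. The kernels in Section \ref{kern} are a fractional form of the familiar step of passing to a spread link \cite{ALWZ,KZ}, and are defined as in the theory of log-optimal portfolios \cite[Chapter 16]{CT}. Following a conditioned process until its drift is nearly constant is an idea from stochastic localization; see Eldan \cite{Eldan}. Section \ref{fin} uses an approximate form of the comparison of point processes by their conditional intensities \cite{GK}. Other couplings of spread measures with product measures are described by Li \cite{Li}.

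\section{Proof of Theorems \ref{main} and \ref{seed}}\label{proof}
We plant a random edge in Poisson noise and then trade the planted points for a little more noise. There are three stages. First we show that when the noise level is a large constant, most planted points cannot be told apart from it. Second, we show that at a much larger noise level $s$, deleting such a point leaves a plausible configuration, except with probability $e^{-(1-\e)s}$. The constant $1$ arises here. Roughly speaking, an event more likely than this can clear the noise from only $(1-\e)\k$ vertices, and a spread set can avoid that many. Third, we delete the planted points. Part (b) of Theorem \ref{main} is left to Section \ref{appl}.

Fix $\e,\delta,\g,K$, where we may assume $\e<1$. Let $\f(u)=u\log u-u+1$. Put $\a=\e/20$ and choose $\eta\in(0,1/2)$ with $\f(\eta)\ge1-\e/8$. We will then choose a large $\tau$, and finally $\Lambda$ and $s_0$. These constants depend only on $\e,\delta,\g,K$.

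Points arrive at the vertices of $X$ by independent Poisson processes of rate $1/\k$, and $W_t$ is the set of points that have arrived by time $t$. The occupied vertices form $X_p$ with $p=1-e^{-t/\k}$. A {\em configuration} is a finite set of points, each lying at a vertex. We write $+$ for disjoint union and regard subsets of $X$ as configurations. Points at the same vertex are distinct, but all our constructions are invariant under renaming them. So the law of a configuration is a measure on the countable set $\mathbb N^X$.

In Sections \ref{kern} and \ref{one}, $\bB$ is any random subset of $X$ with $|\bB|\le\ell$ that satisfies \eqref{spread} with $\bB,\ell$ in place of $\bA,r$. It is independent of the Poisson processes.

\subsection{A planted set in bounded noise}\label{kern}
For a configuration $B$ whose points lie at distinct vertices, let $\nu(B)$ be the probability that $\bB$ is this set of vertices. For other $B$ let $\nu(B)=0$. Put
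\[w(B)=\nu(B)(\k/\tau)^{|B|},\qquad Z(Y)=\sum_{B\subseteq Y}w(B).\]
A Poisson variable $N$ satisfies $\E Ng(N)=\E N\cdot\E g(N+1)$. Using this at each vertex gives, for any $g\ge0$ and $x\in X$,
\begin{align}
\E\, g(\bB,\bB+W_\tau)&=\E\sum_{B\subseteq W_\tau}w(B)\,g(B,W_\tau),\label{plant}\\
\E\,\one_{x\in\bB}\,g(\bB-x,\bB-x+W_\tau)&=\frac\tau\k\,\E\sum_{B\subseteq W_\tau}w(B+x)\,g(B,W_\tau).\label{cavity}
\end{align}
By \eqref{plant}, $Z$ is the density of $\bB+W_\tau$ with respect to $W_\tau$. Also, given $\bB+W_\tau=Y$, the planted set has law $\pi_Y(B)=w(B)/Z(Y)$ on subsets of $Y$.

Let $\theta=(1+\a)/\tau$ and $m=\lceil\g\ell/2\rceil$. Fix $Y$ with $Z(Y)>0$. Among probability vectors $\rho$ on $\set{S\subseteq Y:|S|\le m}$, maximize the concave function
\[\sum_B\pi_Y(B)\log\Phi(B),\qquad\text{where }\Phi(B)=\sum_{S\subseteq B}\rho(S)\theta^{-|S|}.\]
The maximum is nonnegative, since $\rho(\emptyset)=1$ is allowed. To make the choice canonical, take the maximizer of least Euclidean norm. Given $Y$ and a planted set $B\subseteq Y$, the {\em kernel} $\bS$ is the random subset of $B$ that equals $S$ with probability $\rho(S)\theta^{-|S|}/\Phi(B)$. We write $\Pr_Y$ for the joint law of $B\sim\pi_Y$ and its kernel.

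\begin{lemma}\label{kernel}
\begin{enumerate}[(i)]
\item If $\rho(S)>0$, $|S|<m$ and $z\in Y\setminus S$, then $\Pr_Y(z\in B\mid\bS=S)\le\theta$.
\item The kernel of $\bB$ in $\bB+W_\tau$ satisfies
$\displaystyle\E|\bS|\le\frac{(1+K^2)\ell}{\lfloor\sqrt\tau\rfloor\log(1+\a)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Moving $\rho$ toward the point mass at $S$ cannot increase the objective. Hence
\begin{equation}\label{kkt}
\theta^{-|S|}\sum_{B\supseteq S}\frac{\pi_Y(B)}{\Phi(B)}\le1\qquad\text{whenever }|S|\le m.
\end{equation}
The $\rho$-average of the left side is $1$, so equality holds when $\rho(S)>0$. For such $S$ it follows that
\begin{equation}\label{cond}
\Pr_Y(B\mid\bS=S)=\frac{\pi_Y(B)}{\theta^{|S|}\Phi(B)}\qquad\text{for }B\supseteq S.
\end{equation}
Summing over $B\ni z$ and applying \eqref{kkt} to $S+z$ proves (i).

For (ii), let $M_S(Y)=\tau^{|S|}\sum_{S\subseteq B\subseteq Y}w(B)$. By \eqref{cond} and Jensen's inequality,
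\[\E_Y\brac{\log(\theta^{|S|}\Phi(B))\mid\bS=S}\le\log\sum_{B\supseteq S}\pi_Y(B)=\log\frac{M_S(Y)}{\tau^{|S|}Z(Y)}.\]
Average over $\bS$ and over $Y=\bB+W_\tau$. We have $\E\log\Phi\ge0$ by the choice of $\rho$, and $\E\log Z(Y)\ge0$ because it is a relative entropy. Therefore
\begin{equation}\label{lower}
\log(1+\a)\,\E|\bS|\le\E\log M_\bS(\bB+W_\tau).
\end{equation}

We bound the right side by a high moment. Fix $S$ with $|S|\le m$ and a configuration $J\supseteq S$. Split each set counted by $M_S(J+W_\tau)$ into its part $R$ in $J$ and its part in $W_\tau$. As in \eqref{plant}, for any $g\ge0$,
\begin{equation}\label{rec}
\E\,(M_Sg)(J+W_\tau)=\sum_{S\subseteq R\subseteq J}\ \sum_{R'\subseteq X}\tau^{|S|}(\k/\tau)^{|R|}\nu(R+R')\ \E\,g(J+R'+W_\tau).
\end{equation}
Only $|R'|\le\ell$ contributes. The sum of $\nu(R+R')$ over $R'$ is $\Pr(R\subseteq\bB)$, read as $0$ if $R$ repeats a vertex. If $|R|>\lceil\g\ell\rceil$ then $|R|\ge2m\ge2|S|$. So in both cases of \eqref{spread} we have $\k^{|R|}\Pr(R\subseteq\bB)\le K^{2|R\setminus S|}$, and the coefficients in \eqref{rec} add up to at most $(1+K^2/\tau)^{|J|}$.

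Let $L=\lfloor\sqrt\tau\rfloor$ and apply \eqref{rec} $L$ times, starting from a fixed value $J=B$ of $\bB$. At each application $|J|\le L\ell$, so
\[\E\,M_S(B+W_\tau)^L\le(1+K^2/\tau)^{L^2\ell}\le e^{K^2\ell}.\]
There are at most $2^\ell$ choices of $S\subseteq B$. By Jensen's inequality again,
\[L\,\E\log M_\bS(\bB+W_\tau)\le\log\E\sum_{S\subseteq\bB,\ |S|\le m}M_S(\bB+W_\tau)^L\le(1+K^2)\ell.\]
With \eqref{lower} this proves (ii).
\end{proof}

Let $B$ be a possible value of $\bB$ and let $x\in B$. We call $(B,x)$ {\em good} if the kernel of $B$ in $B+W_\tau$ satisfies
\[\Pr(x\notin\bS\text{ and }|\bS|<m)\ge5/6,\]
and {\em bad} otherwise. Any permutation of $X$ that preserves the law of $\bB$ preserves goodness. Since $\ell\le2m/\g$, the number of $x\in\bB$ for which $x\in\bS$ or $|\bS|=m$ is at most $2|\bS|/\g$. So by Lemma \ref{kernel}(ii) we can take $\tau$ large enough that
\begin{equation}\label{fewbad}
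\E\,|\set{x\in\bB:(\bB,x)\text{ is bad}}|\le12\,\E|\bS|/\g\le\delta\ell/2.
\end{equation}
We also take $\tau$ large enough that
\begin{equation}\label{tail}
\Pr\brac{\mathrm{Poisson}((1-\e/8)\tau)+1\le(1-\e/10)\tau}\ge5/6.
\end{equation}

\subsection{Deleting one planted point}\label{one}
\begin{lemma}\label{key}
There are $\Lambda$ and $s_0$ such that for all $s\ge s_0$, all $x\in X$ and all functions $f$ from configurations to $[0,1]$,
\[\E\,\one_{\set{x\in\bB,\ (\bB,x)\text{ good}}}f(\bB-x+W_s)\le\frac\Lambda\k\,\E f(\bB+W_s)+e^{-(1-\e)s}\,\Pr(x\in\bB).\]
\end{lemma}
\begin{proof}
Let $\cG$ be the event in the indicator, and put $Y_t=\bB-x+W_t$. Define
\[\mu_1(Y)=\Pr(\cG,\ Y_s=Y),\quad\mu_0(Y)=\Pr(\bB+W_s=Y),\quad\cE=\set{Y:\mu_1(Y)>\tfrac\Lambda\k\mu_0(Y)}.\]
It suffices to prove that $\mu_1(\cE)\le e^{-(1-\e)s}\Pr(\cG)$. Suppose that this fails. Let $\Q$ be the law of $\bB$ and the Poisson processes, conditioned on $\cG\cap\set{Y_s\in\cE}$. Its relative entropy with respect to $\Pr(\cdot\mid\cG)$ is less than $(1-\e)s$.

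\medskip\noindent{\bf Step 1: a window in which the noise is nearly Poisson.}
Let $\cF_t$ be generated by $\bB$ and the arrivals up to time $t$, and let $h_t(Y)=\Pr(Y+W_{s-t}\in\cE)$. Under $\Q$, points arrive at $y\in X$ at rate $\lambda_t(y)/\k$, where
\begin{equation}\label{rate}
\lambda_t(y)=h_t(Y_t+y)/h_t(Y_t).
\end{equation}
Note that $\lambda_t$ depends only on $Y_t$, and not on which of its points are planted.

For $t<s$, if $h_t(Y)=0$ then $h_t(Y+y)=0$. Under $\Pr(\cdot\mid\cG)$ the process $h_t(Y_t+y)$ is a martingale, and the density of $\Q$ on $\cF_t$ is proportional to $h_t(Y_t)$. Hence $\lambda_t(y)$ is a $\Q$-martingale on $[0,s)$. By convexity,
\[I(t)=\frac1\k\sum_{y\in X}\E_\Q\,\f(\lambda_t(y))\]
is nondecreasing. More precisely, put $d(u,v)=u\log(u/v)-u+v=\f(u)-\f(v)-(u-v)\log v$, with $d(0,0)=0$. Then
\begin{equation}\label{incr}
\frac1\k\sum_y\E_\Q\,d(\lambda_{t'}(y),\lambda_t(y))=I(t')-I(t)\qquad\text{for }t\le t'<s.
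\end{equation}

We use the following standard consequence of the likelihood ratio formula for point processes \cite[Chapter VI]{Bre}. A process with rates $u_t(y)$ has relative entropy $\E\int\sum_yd(u_t(y),v(y))\,dt$ with respect to a Poisson process with rates $v(y)$. Taking $v=1/\k$ gives $\int_0^sI(t)\,dt\le(1-\e)s$. As $I$ is nonnegative and nondecreasing,
\begin{equation}\label{Ibound}
I(\e s/2)\le\frac{1-\e}{1-\e/2}\le1-\e/2.
\end{equation}
Put $b=\tau/\eta$. By the pigeonhole principle there is an interval $[t_0,t_1]\subseteq[0,\e s/2]$ of length $b$ with
\[I(t_1)-I(t_0)\le\zeta,\qquad\text{where }\zeta=1/\lfloor\e s/(2b)\rfloor.\]
Write $\lambda=\lambda_{t_0}$ and $\lambda'=\lambda_{t_1}$, and let $V$ be the set of points that arrive in this interval. Apply the entropy formula on the interval, conditionally on $\cF_{t_0}$, with $v=\lambda/\k$. By \eqref{incr} the result is at most $b\zeta$ on average. By Pinsker's inequality, the joint law of $\cF_{t_0}$ and $V$ is within total variation distance $\sqrt{b\zeta/2}$ of the law in which, given $\cF_{t_0}$, the configuration $V$ is Poisson with mean $b\lambda(y)/\k$ at each $y$.

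\medskip\noindent{\bf Step 2: leveling the noise.}
Let $\psi(u)=\max\set{0,1-u/\eta}$ and perform the following experiment.
\begin{enumerate}[1.]
\item Form $V^*\subseteq V$ by keeping each point at $y$ independently with probability $a(y)=\min\set{1,\eta/\lambda(y)}$.
\item Independently, draw a Poisson configuration $D$ with mean $\tau\psi(\lambda'(y))/\k$ at each $y$.
\item Draw the kernel $\bS$ of $\bB$ in $\bB+V^*+D$.
\end{enumerate}
Let $\Xi$ be the likelihood ratio of item 1 with respect to keeping every point with probability $\eta$. That is,
\[\Xi=\prod_{z\in V^*}\frac{a(z)}\eta\prod_{z\in V\setminus V^*}\frac{1-a(z)}{1-\eta}.\]
The experiment is a {\em success} if $\Xi\le6e^{4b}$ and
\begin{equation}\label{succ}
(|D|+1)\theta\le1-\a,\qquad x\notin\bS,\qquad|\bS|<m.
\end{equation}
We claim that if $s_0$ is large then
\begin{equation}\label{succlow}
\Q(\text{success})\ge\e/10.
\end{equation}

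We first replace $\lambda'$ by $\lambda$ in item 2. The function $v\mapsto\psi(v^2)$ is $(2/\sqrt\eta)$-Lipschitz and vanishes for $v\ge\sqrt\eta$. Also $(\sqrt u-\sqrt v)^2\le d(u,v)$, and $\f\ge1/2$ on $[0,\eta]$. So by Cauchy--Schwarz, \eqref{incr} and \eqref{Ibound}, the cost of the replacement in total variation is at most
\[\frac\tau\k\sum_y\E_\Q|\psi(\lambda'(y))-\psi(\lambda(y))|\le\frac{2\tau\sqrt\zeta}{\sqrt\eta}\brac{\frac1\k\sum_y\Q\brac{\min\set{\lambda(y),\lambda'(y)}<\eta}}^{1/2}\le4\tau\sqrt{\zeta/\eta}.\]
Next we replace $V$ by the Poisson configuration from Step 1. Both costs tend to $0$ as $s\to\infty$. So it is enough to show that the modified experiment succeeds with probability at least $\e/8$.

By \eqref{Ibound} and Markov's inequality, with probability at least $\e/4$ we have
\begin{equation}\label{cheap}
\frac1\k\sum_y\f(\lambda(y))\le1-\e/4.
\end{equation}
Condition on any outcome of $\cF_{t_0}$ satisfying \eqref{cheap}. We check three events, each of conditional probability at least $5/6$.

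First, $V^*+D$ is Poisson with mean $(b\min\set{\lambda(y),\eta}+\tau\psi(\lambda(y)))/\k=\tau/\k$ at each $y$. So it is a copy of $W_\tau$. Since $(\bB,x)$ is good, the last two conditions in \eqref{succ} hold with probability at least $5/6$.

Second, $\psi\le\f/\f(\eta)$, so $|D|$ is Poisson with mean at most $\tau(1-\e/4)/(1-\e/8)\le(1-\e/8)\tau$. By \eqref{tail}, with probability at least $5/6$ we have $(|D|+1)\theta\le(1-2\a)(1+\a)\le1-\a$.

Third, each point of $V$ at $y$ contributes to $\Xi$ an independent factor of mean $1+\frac{(a(y)-\eta)^2}{\eta(1-\eta)}$. Hence
\begin{equation}\label{Xi}
\E\,\Xi=\exp\brac{\frac b\k\sum_y\frac{\lambda(y)(a(y)-\eta)^2}{\eta(1-\eta)}}\le e^{4b},
\end{equation}
and $\Xi\le6e^{4b}$ with probability at least $5/6$.

{\bf Explanation for \eqref{Xi}:} by \eqref{cheap} it suffices that $\lambda(a-\eta)^2\le2\eta\f(\lambda)$ at each vertex. If $\lambda<\eta$, the left side is at most $\eta$ and $\f(\lambda)\ge1/2$. If $\lambda\ge\eta$, the left side is $\eta^2(1-\lambda)^2/\lambda$, and Taylor's theorem gives $(1-\lambda)^2\le2\max\set{1,\lambda}\f(\lambda)$.

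The modified experiment therefore succeeds with probability at least $\frac\e4\cdot\frac12$. This proves \eqref{succlow}.

\medskip\noindent{\bf Step 3: success is unlikely.}
We return to the original experiment and undo the conditioning:
\[\mu_1(\cE)\,\Q(\text{success})=\E\brac{\one_\cG\,h_{t_1}(Y_{t_1})\,\one_{\text{success}}}.\]
The experiment is well defined whenever $h_{t_1}(Y_{t_1})>0$. Success requires $\Xi\le6e^{4b}$, so we may change item 1 to keep each point with probability $\eta$, at the cost of this factor. Writing $\E'$ for the new expectation,
\begin{equation}\label{change}
\mu_1(\cE)\,\Q(\text{success})\le6e^{4b}\,\E'\brac{\one_{x\in\bB}\,h_{t_1}(Y_{t_1})\,\one_{\eqref{succ}}}.
\end{equation}
Now $V^*$ and $U=W_{t_1}\setminus V^*$ are copies of $W_\tau$ and $W_{t_1-\tau}$, independent of each other and of $\bB$. Put $Y^*=\bB-x+V^*$, so that $Y_{t_1}=Y^*+U$. By \eqref{rate}, the law of $D$ depends only on $Y^*+U$; this is why item 2 uses $\lambda'$. So by \eqref{cavity} the expectation in \eqref{change} equals
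\begin{equation}\label{sum}
\frac\tau\k\,\E\Big(h_{t_1}(Y^*+U)\sum_{B'\subseteq Y^*}w(B'+x)\,\Pr\big(\text{$D$ and the kernel of $B'+x$ in $\widehat Y$ satisfy \eqref{succ}}\big)\Big).
\end{equation}
In \eqref{sum}, $Y^*$ is a copy of $W_\tau$, the configuration $D$ is drawn from $Y^*+U$ as before, $\widehat Y=Y^*+x+D$, and the inner probability is over the kernel alone.

Fix $Y^*$ and $D$. We may assume that $(|D|+1)\theta\le1-\a$ and $Z(\widehat Y)>0$, since otherwise the inner sum is zero. Call $S$ {\em admissible} if $S\subseteq Y^*$ and $|S|<m$. With $x$ denoting the added point, the inner sum is at most
\[Z(\widehat Y)\,\Pr_{\widehat Y}(x\in B,\ \bS\text{ admissible}).\]
For each admissible $S$ of positive probability, Lemma \ref{kernel}(i) gives
\[\Pr_{\widehat Y}(x\in B\mid\bS=S)\le\theta\quad\text{and}\quad\Pr_{\widehat Y}(B\subseteq Y^*\mid\bS=S)\ge1-(|D|+1)\theta\ge\a.\]
So the inner sum is at most $\frac\theta\a Z(\widehat Y)\Pr_{\widehat Y}(B\subseteq Y^*)=\frac\theta\a Z(Y^*)$. By \eqref{plant} and the definition of $\cE$, the quantity \eqref{sum} is then at most
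\[\frac2{\a\k}\,\E\brac{Z(Y^*)\,h_{t_1}(Y^*+U)}=\frac2{\a\k}\,\mu_0(\cE)\le\frac2{\a\Lambda}\,\mu_1(\cE).\]
Thus $\Q(\text{success})\le12e^{4b}/(\a\Lambda)$. For $\Lambda>120e^{4b}/(\a\e)$ this contradicts \eqref{succlow}.
\end{proof}

\subsection{Finishing the proof}\label{fin}
Let $s\ge s_0$. Let $F$ be an increasing function from configurations to $[0,1]$, and put $\nabla_xF(Y)=F(Y+x)-F(Y)\in[0,1]$.

\begin{proof}[Proof of Theorem \ref{main}(a) and (c)]
Let $X'$ be a nonempty union of $\Gamma$-orbits and let $\bB=\bA\cap X'$. By edge transitivity, $\ell=|\bB|$ is a constant between $1$ and $r$, and so Sections \ref{kern} and \ref{one} apply. Goodness is $\Gamma$-invariant. So if an orbit $O\subseteq X'$ contains the vertex of some bad pair, then by \eqref{homog} every value of $\bB$ has at least $\delta|\bB\cap O|$ vertices in $O$ that form bad pairs with it. By \eqref{fewbad} this cannot happen for every $O$. Fix an orbit $O\subseteq X'$ all of whose pairs are good.

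For $0\le u\le1$, let $T_u$ be the random operation that deletes each point lying in $O$ independently with probability $u$, and then adds Poisson points with mean $u(s+\Lambda)/\k$ at each vertex of $O$. Let $W^O_t$ denote an independent copy of $W_t$ restricted to $O$. Then $T_u(W_s)$ has the law of $W_s+W^O_{u\Lambda}$. So, in law, $T_u$ thins the planted points in $O$ and raises the noise there to level $s+u\Lambda$. Differentiating in the deletion probabilities and in the Poisson means,
\[\frac d{du}\,\E F(T_u(\bB+W_s))=\sum_{x\in O}\brac{\frac\Lambda\k\,\E f_x(\bB+W_s)-\E\,\one_{x\in\bB}f_x(\bB-x+W_s)},\]
where $f_x(Y)=\E\,(\nabla_xF)(T_uY)$. We apply Lemma \ref{key} to each term and integrate over $u$ to get
\begin{equation}\label{orbit}
\E F((\bB\setminus O)+W_s+W^O_\Lambda)\ge\E F(\bB+W_s)-|\bA\cap O|\,e^{-(1-\e)s}.
\end{equation}

Start with $X'=X$ and use \eqref{orbit} repeatedly, each time replacing $X'$ by $X'\setminus O$ and $F(Y)$ by $\E F(Y+W^O_\Lambda)$. Each orbit receives its extra noise once, and so
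\[\E F(W_{s+\Lambda})\ge\E F(\bA+W_s)-re^{-(1-\e)s}.\]
For $p<1$ take $s=-\k\log(1-p)\ge\k p$. Then $W_s$ occupies $X_p$, and $W_{s+\Lambda}$ occupies each vertex with probability at most $p+\Lambda/\k$. This proves (c) when $s\ge s_0$. If $s<s_0$ then (c) is trivial for $C\ge e^{s_0}$, and it is also trivial for $p=1$. For (a), apply (c) at density $p-C/\k$ to the family of sets containing an edge, and enlarge $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{seed}]
Let $F$ be the indicator that the occupied vertices contain an edge. Put $t=\log(2/\delta)$ and $\beta=t/J$, where $J$ is a large integer. Let $\bB_0=\bA$. To get $\bB_{j+1}$, delete from $\bB_j$ each $x$ for which $(\bB_j,x)$ is good, independently with probability $\beta$. Here goodness refers to the law of $\bB_j$, with $\ell=r$. This law satisfies \eqref{spread} because $\bB_j\subseteq\bA$. By \eqref{fewbad},
\[\E|\bB_{j+1}|-\delta r/2\le(1-\beta)(\E|\bB_j|-\delta r/2).\]
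So $\bT=\bB_J$ has $\E|\bT|\le\delta r/2+e^{-t}r=\delta r$.

Let $s_j=s+j\beta\Lambda$. Expanding to first order in $\beta$, we find that $\E F(\bB_{j+1}+W_{s_{j+1}})-\E F(\bB_j+W_{s_j})$ equals
\[\beta\sum_{x\in X}\brac{\frac\Lambda\k\,\E\nabla_xF(\bB_j+W_{s_j})-\E\,\one_{\set{x\in\bB_j,\ (\bB_j,x)\text{ good}}}\nabla_xF(\bB_j-x+W_{s_j})}+O(\beta^2).\]
The implied constant depends only on $r+\Lambda|X|/\k$. By Lemma \ref{key} the main term is at least $-\beta re^{-(1-\e)s}$. We have $F(\bA+W_s)=1$, so summing over $j$ gives, for $J$ large enough,
\[\E F(\bT+W_{s+t\Lambda})\ge1-2tre^{-(1-\e)s}.\]
Take $s=\k p-t\Lambda$. If this is less than $s_0$, the theorem holds with $\bT=\emptyset$ and a large $C$.
\end{proof}

\section{Rainbow Hamilton cycles and perfect matchings}\label{appl}
To handle colors we use the lifting of \cite{BFM,HY}. It loses a factor $e$ in ordinary spread, but almost nothing on small sets. For $q\ge r$, let $\cH^*$ be the hypergraph on $X\times[q]$ whose edges are the sets $\set{(x,c(x)):x\in A}$, where $A\in\cH$ and $c:A\to[q]$ is injective.

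\begin{Proposition}\label{lift}
Let $0<\e<1$. If $\cH$ is $r$-uniform, $\delta$-homogeneous and $(\k,\g,K)$-spread, then $\cH^*$ is $\delta$-homogeneous and $((1-\e)\k q,\min\set{\g,\e},eK)$-spread.
\end{Proposition}
\begin{proof}
The product of $\Gamma$ and the symmetric group on $[q]$ is transitive on $\cH^*$. Each element of $\Gamma_A$ can be paired with a permutation of the colors so as to fix a given colored copy of $A$. So \eqref{homog} is inherited.

A set of $j$ colored vertices lies in no edge unless its vertices are distinct and its colors are distinct. In that case, if $S$ is its projection to $X$, it lies in a random edge with probability $\Pr(S\subseteq\bA)/(q)_j$, where $(q)_j=q(q-1)\cdots(q-j+1)$. Now $(q)_j\ge(q/e)^j$ for all $j\le q$, and $(q)_j\ge((1-\e)q)^j$ for $j\le\lceil\e r\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Apply Proposition \ref{lift} and part (a), both with $\e/2$. They show that $(X\times[q])_{p/q}$ contains an edge of $\cH^*$, except with probability at most $Cre^{-(1-\e)\k p}$. We pass to the colored model one vertex $x$ at a time, by McDiarmid's argument \cite{McD} as used in \cite{HY}. Condition on everything away from $x$. Either a rainbow edge is already present, or there is a set of $j\ge0$ colors such that one appears exactly when $x$ is present with a color from this set. This has probability $1-(1-p/q)^j$ in the product model, and probability $jp/q$ in the colored model. The second is at least the first.
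\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
The first statement follows from Theorem \ref{main}(b), with both the theorem and local uniformity applied with a sufficiently small $\e$. For the second, a rainbow edge uses all $r$ colors. W.h.p.\ $|X_p|\le(1-\e/2)r\log r$, and then w.h.p.\ some color is missing, by the classical coupon collector theorem.
\end{proof}

\begin{Proposition}\label{examples}
The Hamilton cycles of $K_n$ form a locally uniform sequence of $1$-homogeneous hypergraphs. So do the perfect matchings of the complete $k$-uniform hypergraph on $n$ vertices, for fixed $k\ge2$ and $k\mid n$.
\end{Proposition}
\begin{proof}
In both cases the symmetric group is transitive on pairs $(A,x)$ with $x\in A$, which gives homogeneity.

For Hamilton cycles, $r=n$ and $|X|/r=(n-1)/2$. A union of $c$ disjoint paths with $j<n$ edges in all lies in a random Hamilton cycle with probability $2^c/(n-1)_j\le2^j/(n-1)_j$. This is at most $(2/(n-j))^j$, which suffices for $j\le\lceil\g n\rceil$ when $\g$ is small. It is also at most $(2e/(n-1))^j$. For large $n$ the latter bound holds for a whole cycle too, since that has probability $2/(n-1)!$.

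For perfect matchings, $r=n/k$ and $|X|/r=\Delta=\binom{n-1}{k-1}$. A matching with $j$ edges lies in a random perfect matching with probability
\[P_j=\prod_{i=0}^{j-1}\binom{n-ik-1}{k-1}^{-1}.\]
If $j\le\lceil\g r\rceil$, with $\g$ small and $n$ large, each factor is at most $1/((1-\e)\Delta)$. The factors increase with $i$, so for every $j$, Stirling's formula gives
\[P_j^{1/j}\le P_r^{1/r}=\brac{\frac{r!\,k!^r}{n!}}^{1/r}=\frac{e^{k-1}+o(1)}\Delta.\qedhere\]
\end{proof}

So the sharp threshold for a rainbow Hamilton cycle in $G_{n,p}$ with exactly $n$ colors is $2\log n/n$. Its order of magnitude is due to Bal and Frieze \cite{BaF}, while Ferber and Krivelevich \cite{FK} showed that half this density suffices with $(1+o(1))n$ colors. Similarly, the sharp threshold for a rainbow perfect matching in a random $k$-uniform hypergraph with exactly $n/k$ colors is $\log n/\binom{n-1}{k-1}$. Below this density there are isolated vertices, so forgetting the colors recovers Kahn's theorem \cite{K1}.

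\section{Final thoughts}\label{final}
We conjecture that Theorem \ref{main} holds with no symmetry assumption. One could try to shrink the seed in Theorem \ref{seed} again and again. This takes about $\log r/\log(1/\delta)$ rounds, each adding noise of level at least $\Lambda$. It would therefore need $\Lambda=o(\log(1/\delta))$, and our proof gives only $\Lambda=\exp(O(\delta^{-2}))$. Homogeneity gets around this by letting different rounds spend their noise on disjoint sets of vertices.

Two further questions remain. We do not know whether the constant $1$ is also correct for the integral expectation threshold of \cite{PP}, as our proof uses a spread measure throughout. Also, we do not know whether $\e$ can be taken to be zero in Theorem \ref{main}(a) for $\k$-spread hypergraphs. That would bound the threshold by $(\log r+O(1))/\k$, which is the precision known for perfect matchings \cite{K2}.

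\end{document}
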